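\documentclass[letterpaper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{asm}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ls}{\Lambda_*}

\title{Global Regularity of the Annealed Rate Function\\ for Random Walks in Random Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This paper concerns the annealed large deviation rate function of a random walk in a uniformly elliptic, i.i.d.\ random environment (RWRE) on $\Z^d$. We show that it is analytic and strictly convex outside its radial linear pieces, and continuously differentiable away from the origin. No ballisticity or small disorder is assumed. For $d\geq 2$ and all non-nestling laws outside a degenerate class, we also determine its singularities exactly.

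\section{Introduction and Statement of Main Results}

Let $\cE:=\{e\in\Z^d:\|e\|_1=1\}$. An environment is a family $\w=\{\w(x,\cdot)\}_{x\in\Z^d}$ of probability vectors on $\cE$, chosen according to a law $P$. Under the \emph{quenched} law $P_\w$, the walk $X_n$ starts at $0$ and steps from $x$ to $x+e$ with probability $\w(x,e)$. The \emph{annealed} law is $\P:=\int P_\w\,P(d\w)$. We write $E_P$, $E_\w$ and $\E$ for the corresponding expectations. Two assumptions are in force throughout.

\begin{asm}\label{iid}
The vectors $\w(x,\cdot)$, $x\in\Z^d$, are i.i.d.\ under $P$.
\end{asm}
\begin{asm}\label{ue}
There is a $\kappa_0>0$ such that $P(\w(0,e)\geq\kappa_0)=1$ for all $e\in\cE$.
\end{asm}

Let $\cS$ be the support of the law of $\w(0,\cdot)$. The law $P$ is \emph{nestling} if $0$ lies in the convex hull of the drifts $\sum_e p(e)e$, $p\in\cS$, and \emph{non-nestling} otherwise. Our starting point is the following result.

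\begin{thm}[Varadhan \cite{V}]\label{varadhan}
Under $\P$, the sequence $X_n/n$ satisfies a large deviation principle with a convex, good rate function $H$. The zero set of $H$ is a single point $v_P$ if $P$ is non-nestling. It is a line segment containing the origin, possibly reduced to a point, if $P$ is nestling.
\end{thm}

The interior of the set where $H$ is finite is $D:=\{v:\|v\|_1<1\}$. By Varadhan's Lemma and convexity, $H$ is the Fenchel--Legendre transform of
\[
\Lambda(\theta):=\lim_{n\to\infty}\frac1n\log \E e^{\theta\cdot X_n},\qquad\theta\in\R^d .
\]

When $d=1$, the shape of $H$ was described by Comets, Gantert and Zeitouni \cite{CGZ}. When $d\geq2$, the known regularity results are local. Peterson \cite[Theorem 6.3.1]{P} and, independently, Yilmaz \cite{Y} proved that $H$ is analytic in a neighborhood of $v_P$ when $P$ is non-nestling. For nestling laws satisfying Sznitman's condition (T), Yilmaz \cite{Y} and Peterson and Zeitouni \cite{PZ} described $H$ near the segment $(0,v_P]$, where $v_P$ is the limiting velocity. There $H$ is $C^1$, it is analytic on each side of a hypersurface through $v_P$, and it is linear along rays on the side facing the origin.

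Ram\'irez, Rolla, Sabot and Weng \cite{RRSW}, using \cite{O}, recently showed that (T) follows from directional transience. They also found a conical singularity of $H$ at the origin for a large class of laws. For $d\geq4$ and small disorder, Bazaes, Mukherjee, Ram\'irez and Saglietti \cite{BMRS} compared $H$ with the quenched rate function on compact subsets of $D\setminus\{0\}$. To our knowledge, even the differentiability of $H$ at a general velocity has remained open.

The linear pieces found in these works all lie in the set
\[
\cL:=\{v\in D: H \text{ is affine on the segment } [0,v]\}.
\]
Our main result says that they are the only obstruction to strict convexity and analyticity.

\begin{thm}\label{main}
Let Assumptions \ref{iid} and \ref{ue} hold, and let $d\geq1$. Then $\cL$ is a compact subset of $D$, and
\begin{itemize}
\item[(a)] $H$ is analytic on $D\setminus\cL$, with positive definite Hessian;
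\item[(b)] $H$ is continuously differentiable on $D\setminus\{0\}$.
\end{itemize}
\end{thm}

Part (a) is deduced from the following dual statement.

\begin{thm}\label{dual}
Let Assumptions \ref{iid} and \ref{ue} hold, and let $d\geq 1$. Then $\Lambda$ is analytic, with positive definite Hessian, on the whole set $\{\theta:\Lambda(\theta)>\min\Lambda\}$.
\end{thm}

\noindent\textbf{Remarks:}\\
\textbf{1.} These statements are sharp. The function $H$ is not strictly convex in any neighborhood of a point of $\cL\setminus\{0\}$. By Theorem \ref{nonflat} below, it need not be differentiable at $0$, and $C^1$ cannot be replaced by $C^2$ in (b).\\
\textbf{2.} If $P$ is non-nestling, then $H(0)>H(v_P)=0$, and $\nabla H(v_P)=0$ by (b). Hence $v_P\notin\cL$, and Theorem \ref{main} contains the theorem of Peterson and Yilmaz.

\medskip
To describe $H$ on $\cL$ itself, let
\[
\phi(\theta):=\max_{p\in\cS}\log\sum_{e\in\cE}p(e)e^{\theta\cdot e}.
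\]
This function is strictly convex and tends to infinity, so it has a unique minimizer $\theta_*$. Put $\lambda_*:=\phi(\theta_*)$. In the terminology of \cite{RRSW}, $P$ is \emph{flat} if $\sum_e\w(0,e)e^{\theta_*\cdot e}$ is $P$-a.s.\ constant. Nestling laws have $\theta_*=0$ and are flat. A non-nestling law has $\theta_*\neq0$, so it can be flat only if $\cS$ lies in a proper affine subspace of the simplex of probability vectors.

\begin{thm}\label{nonflat}
Let Assumptions \ref{iid} and \ref{ue} hold, let $d\geq2$, and suppose that $P$ is not flat. Then:
\begin{itemize}
\item[(a)] The subdifferential $\partial H(0)$ is a convex body whose boundary is analytic and has positive Gaussian curvature.
\item[(b)] $\cL=\{r\xi:\xi\in S^{d-1},\,0\leq r\leq r_0(\xi)\}$ for an analytic function $r_0:S^{d-1}\to(0,\infty)$.
\item[(c)] $H$ is analytic at $v\in D$ if and only if $v\notin\{0\}\cup\partial\cL$. It is not differentiable at $0$, and it is not $C^2$ in any neighborhood of a point of $\partial\cL$.
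\end{itemize}
\end{thm}

\noindent\textbf{Remarks:}\\
\textbf{1.} For these laws, it was shown in \cite[Theorem 2.1(iii)]{RRSW} that $\partial H(0)$ has non-empty interior and that $\cL$ contains a neighborhood of the origin. The regularity statements in Theorem \ref{nonflat} are new.\\
\textbf{2.} Theorems \ref{main} and \ref{dual} include all flat laws. For flat laws, however, we do not decide whether $H$ is also analytic in the interior of $\cL\setminus\{0\}$, beyond the regions treated in \cite{PZ}.

\medskip
As in \cite{P,PZ,Y}, we identify $\Lambda$ through a renewal equation for the regeneration times of Sznitman and Zerner \cite{SZ}. Those papers use tail estimates for the untilted walk, which restricts them to small $\theta$. We need exponential tails under an arbitrary tilt. Such an estimate is called a \emph{mass gap} in the theory of irreducible bridges, which goes back to Kesten \cite{K} and Chayes and Chayes \cite{CC}. For annealed walks in random potentials, mass gaps were proved by Flury \cite{F} and by Ioffe and Velenik \cite{IV1,IV2}, and Theorem \ref{nonflat} is modeled on \cite{IV2}. These results concern self-interactions of a definite sign, which the annealed weights of a RWRE do not have in general.

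We use instead the fact that, after tilting by $\theta_*$, the transition kernel is substochastic in \emph{every} environment. The part of a path between its first arrival at a level and its last passage above that level can then be summed out with the environment fixed. The remaining parts lie in disjoint slabs and are independent.

The paper is organized as follows. Section \ref{intro} introduces the tilt and the bridges, and Section \ref{estimates} contains our two main estimates. In Section \ref{analytic} we prove Theorem \ref{dual} and Theorem \ref{main}(a). Theorem \ref{main}(b) is proved in Section \ref{diff}, and Theorem \ref{nonflat} in Section \ref{linear}. Standard facts about convex functions are used freely; see \cite{R}.

\section{Introductory Lemmas}\label{intro}

We write $\|\theta\|:=\max_i|\theta_i|$. Distances between sites are measured with $\|\cdot\|_1$. We consider only environments with $\w(x,\cdot)\in\cS$ for all $x$.

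\subsection{An Exponential Tilt}

The following is Varadhan's formula for $H(0)$ (see \cite{V} and \cite{DRSZ}). We include a short proof.

\begin{lem}\label{minimum}
$\min\Lambda=\Lambda(\theta_*)=\lambda_*$.
\end{lem}
\begin{proof}
Clearly $\Lambda\leq\phi$, so it is enough to show that $\Lambda\geq\lambda_*$. Let $e_1,\dots,e_d$ be the standard basis. By the minimax theorem, there is a $p$ in the convex hull of $\cS$ with
\[
e^{\lambda_*}=\inf_\theta\sum_e p(e)e^{\theta\cdot e}=2\sum_{i=1}^d\sqrt{p(e_i)p(-e_i)}.
\]
Let $f(x):=\prod_i\big(p(-e_i)/p(e_i)\big)^{x_i/2}\cos(\pi x_i/2k)$ on $B:=(-k,k)^d\cap\Z^d$, and let $f:=0$ elsewhere. Then $\sum_ep(e)f(x+e)=e^{\lambda_*}\cos(\pi/2k)f(x)$ on $B$. For each $x\in B$, some element of $\cS$ gives a sum at least this large. So, if $0<z<e^{\lambda_*}\cos(\pi/2k)$, then with positive probability $\sum_e\w(x,e)f(x+e)\geq zf(x)$ for all $x$. On this event $E_\w f(X_n)\geq z^nf(0)$. Hence $\P(X_n\in B)\geq cz^n$ for some $c>0$, which gives $\Lambda\geq\log z$. Now let $k\to\infty$.
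\end{proof}

Define
\[
a(x,e):=\w(x,e)e^{\theta_*\cdot e-\lambda_*}.
\]
This tilt is used for flat laws in \cite{RRSW}. There is a $\kappa>0$ such that, for all $\w$, $x$ and $e$,
\begin{equation}\label{sub}
a(x,e)\geq\kappa\quad\text{and}\quad\sum_{e'\in\cE}a(x,e')\leq1.
\end{equation}
The sum is a.s.\ equal to $1$ exactly when $P$ is flat.

For a nearest neighbor path $\gamma=(\gamma_0,\dots,\gamma_n)$, let $|\gamma|:=n$ and $X(\gamma):=\gamma_n-\gamma_0$, and let $\rho(\gamma)$ be its diameter. We write $\gamma[i,k]:=(\gamma_i,\dots,\gamma_k)$. Put
\[
a_\w(\gamma):=\prod_{i<n}a(\gamma_i,\gamma_{i+1}-\gamma_i),\qquad W(\gamma):=E_P\,a_\w(\gamma).
\]
Note that $a_\w(\gamma)$ depends only on the environment at the \emph{departure sites} $\gamma_0,\dots,\gamma_{n-1}$. Sums over paths are over paths from $0$ unless another starting point is indicated. Let
\[
\Ls(\theta):=\Lambda(\theta_*+\theta)-\lambda_*=\lim_{n\to\infty}\frac1n\log\sum_{|\gamma|=n}W(\gamma)e^{\theta\cdot X(\gamma)}.
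\]
Its Fenchel--Legendre transform is $H_*(v)=H(v)-\theta_*\cdot v+\lambda_*$. It therefore suffices to prove our theorems for $\Ls$ and $H_*$. By Lemma \ref{minimum} and \eqref{sub},
\begin{equation}\label{bounds}
\max\{0,\|\theta\|+\log\kappa\}\leq\Ls(\theta)\leq\|\theta\|.
\end{equation}
Thus $H_*(0)=0$, and
\[
K:=\{\theta:\Ls(\theta)=0\}=\partial H_*(0)
\]
is a compact convex set containing $0$.

Let $\tilde P^x_\w$ be the law of the walk from $x$ which steps according to $a$ and is killed with the remaining probability. Let $\tilde\P:=\int\tilde P_\w^0\,P(d\w)$. The killed walk is alive at the times $0,\dots,\zeta-1$. We let $R$ be the number of sites it visits and $\Delta$ the diameter of its range, so that $\Delta\leq R-1$.

\begin{lem}\label{range}
If $P$ is not flat, then $q:=E_P\sum_ea(0,e)<1$ and $\tilde\P(R>k)\leq q^k$ for all integers $k\geq0$. Moreover, $0$ is an interior point of $K$.
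\end{lem}
\begin{proof}
At the first visit to a site, the environment there is independent of the past. The walk therefore survives its next step with conditional probability $q$, which gives the bound on $R$. If $e^{\|\theta\|}q<1$, then $\sum_{|\gamma|=n}W(\gamma)e^{\theta\cdot X(\gamma)}\leq\tilde\E e^{\|\theta\|R}<\infty$ for all $n$. Hence $\theta\in K$.
\end{proof}

\subsection{Bridges and Regeneration Times}

Fix $\ell\in\R^d$ with $\|\ell\|=1$, and choose $e_\ell\in\cE$ with $\ell\cdot e_\ell=1$. We call $\ell\cdot x$ the \emph{level} of $x$. One step changes the level by at most $1$.

A path $\gamma$ of length $n\geq1$ is a \emph{bridge} if $\ell\cdot\gamma_0\leq\ell\cdot\gamma_i<\ell\cdot\gamma_n$ for all $i<n$. Its height $\ell\cdot X(\gamma)$ is then at least $h_0:=\min\{|\ell_i|:\ell_i\neq0\}$, since its last step goes up. A time $0<\tau<n$ is a \emph{regeneration time} if
\[
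\ell\cdot\gamma_i<\ell\cdot\gamma_\tau\leq\ell\cdot\gamma_k\qquad\text{for all } i<\tau\leq k\leq n.
\]
A bridge without regeneration times is \emph{irreducible}, and $\cI=\cI_\ell$ denotes the set of irreducible bridges from $0$. Cutting at the regeneration times, we see that every bridge is a concatenation of irreducible ones in a unique way.

Given $\theta\in\R^d$ and $\lambda\in\R$, define the weights
\[
w_\w(\gamma):=a_\w(\gamma)e^{\theta\cdot X(\gamma)-\lambda|\gamma|},\qquad w(\gamma):=E_P\,w_\w(\gamma),
\]
and let
\[
\psi(\theta,\lambda)=\psi_\ell(\theta,\lambda):=\sum_{\gamma\in\cI}w(\gamma).
\]
The irreducible factors of a bridge have disjoint departure sites, so $w$ is multiplicative over them. The function $\psi$ is convex, and it is analytic in the interior of $\{\psi<\infty\}$.

We call a path $\alpha$, possibly of length $0$, a \emph{crossing} if the path $\alpha^+$ obtained by prefixing the step $e_\ell$ is a bridge. The \emph{order} of $\alpha$ is the number of irreducible factors of $\alpha^+$. Part (a) of the next lemma is essentially due to Yilmaz \cite{Y}.

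\begin{lem}\label{basic}
\begin{itemize}
\item[(a)] If $\lambda\geq\Ls(\theta)$, then $\psi(\theta,\lambda)\leq1$.
\item[(b)] If $\xi\in\R^d$ and $z\in\R$ satisfy $\xi\cdot X(\gamma)=z|\gamma|$ for all $\gamma\in\cI$, then $\xi=0$.
\item[(c)] If $\psi(\theta,\lambda)\leq1$ and $\lambda\geq0$, then the crossings from $0$ of order at most $k$ have total weight at most $\kappa^{-1}e^{\|\theta\|+\lambda}k$.
\end{itemize}
\end{lem}
\begin{proof}
(a) The total weight of all bridges is $\sum_{k\geq1}\psi(\theta,\lambda)^k$, and this is finite when $\lambda>\Ls(\theta)$. Monotone convergence covers the case $\lambda=\Ls(\theta)$.

(b) The identity extends to all bridges. The single step $e_\ell$ is a bridge, and so is the path with steps $e_\ell,e,e_\ell,e_\ell$ for every $e\in\cE$. Hence $\xi\cdot e=z$ for all $e\in\cE$, which forces $\xi=0$.

(c) We have $w(\alpha^+)\geq\kappa e^{-\|\theta\|-\lambda}w(\alpha)$, and the bridges with at most $k$ factors have total weight at most $k$.
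\end{proof}

\section{Two Estimates for Regeneration Times}\label{estimates}

For a path $\gamma$ from $0$ and a real number $0\leq h\leq\ell\cdot X(\gamma)$, let
\[
T_h:=\min\{i:\ell\cdot\gamma_i\geq h\},\qquad S_h:=\min\{i:\ell\cdot\gamma_k\geq h\text{ for all }k\geq i\}.
\]
At both times the level lies in $[h,h+1)$. We call $\beta_h:=\gamma[T_h,S_h]$ the \emph{return path} at level $h$. Our first estimate says that an irreducible bridge has few return paths in any class whose quenched weight is uniformly summable.

\begin{prop}\label{surgery}
Suppose that $\lambda\geq0$ and $\psi(\theta,\lambda)\leq1$. Let $\cG_\w$ be a set of paths, depending measurably on $\w$. Assume that there are $c,A>0$ such that, for all $\w$ and $x$,
\begin{equation}\label{hyp}
\sum_{\beta\in\cG_\w:\ \beta_0=x,\ |\ell\cdot X(\beta)|\leq1}w_\w(\beta)e^{2c\rho(\beta)}\leq A.
\end{equation}
Let $N(\gamma,\w)$ be the number of integers $1\leq j\leq\ell\cdot X(\gamma)$ with $\beta_j\in\cG_\w$. Then
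\[
\sum_{\gamma\in\cI}E_P\big[w_\w(\gamma)e^{c_1N(\gamma,\w)}\big]\leq C_1.
\]
The constants $c_1,C_1>0$ depend only on $d,\kappa,\ell,c,A$ and an upper bound for $\|\theta\|+\lambda$.
\end{prop}

\begin{proof}
Call a set $J=\{j_1<\dots<j_k\}$ of levels counted by $N(\gamma,\w)$ \emph{admissible} if $S_{j_i}\leq T_{j_{i+1}}$ for all $i<k$. Subsets of admissible sets are admissible. We first show that
\begin{equation}\label{Sigma}
\Sigma_k:=\sum_{\gamma\in\cI}E_P\Big[w_\w(\gamma)\sum_{J\text{ admissible},\,|J|=k}\ \prod_{j\in J}e^{c\rho(\beta_j)}\Big]\leq C_0^{k+1},\qquad k\geq0.
\end{equation}
Here and below, constants have the dependence stated in the proposition.

An admissible set splits $\gamma$ into consecutive pieces $\alpha_0,\beta_{j_1},\alpha_1,\dots,\beta_{j_k},\alpha_k$, and these pieces determine the pair $(\gamma,J)$. Put $j_0:=0$ and $j_{k+1}:=\infty$. Each $\alpha_i$ is a crossing, and its departure sites have levels in $[j_i,j_{i+1})$. Let $\rho_i:=\rho(\beta_{j_i})$ for $1\leq i\leq k$, and let $\rho_0=\rho_{k+1}:=0$.

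Consider a regeneration time of $\alpha_i^+$. Suppose that its level exceeds the initial level of $\alpha_i$ by more than $\rho_i$, and lies more than $\rho_{i+1}$ below the final level of $\alpha_i$. This level is then above all of $\beta_{j_i}$ and below all of $\beta_{j_{i+1}}$, when these are defined. Before $\beta_{j_i}$ the path stays below level $j_i$, and after $\beta_{j_{i+1}}$ it stays at or above level $j_{i+1}$. So we have found a regeneration time of $\gamma$, which is impossible. Since regeneration levels are at least $h_0$ apart, it follows that
\begin{equation}\label{order}
\text{the order of $\alpha_i$ is at most } C(1+\rho_i)(1+\rho_{i+1}).
\end{equation}

Now fix the diameters $\rho_i$, the displacements $X(\beta_{j_i})$, and the crossings $\alpha_i$ up to translation. This fixes the location of every $\alpha_i$. With $\w$ also fixed, sum over the return paths. By \eqref{hyp}, the $i$th sum contributes at most $Ae^{-c\rho_i}$. What remains is $E_P\prod_iw_\w(\alpha_i)$, which equals $\prod_iw(\alpha_i)$ because the departure sites lie in disjoint slabs. Next, sum over the crossings using \eqref{order} and Lemma \ref{basic}(c). There are at most $(2\rho_i+1)^d$ choices for the $i$th displacement, so
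\[
\Sigma_k\leq C^{k+1}\Big(A\sum_{\rho\geq0}(2\rho+1)^d(1+\rho)^2e^{-c\rho}\Big)^k .
\]
This proves \eqref{Sigma}.

Given $\gamma$ and $\w$, we choose one admissible set $J$ greedily. Start with the smallest counted level. After choosing $j$, choose the smallest counted level $j'>j$ with $T_{j'}\geq S_j$, and stop if there is none. Any counted level which is skipped after $j$ is reached by $\beta_j$, so at most $\rho(\beta_j)$ levels are skipped. Therefore $N\leq\sum_{j\in J}(1+\rho(\beta_j))$. Let
\[
\delta:=\frac1{2C_0},\qquad c_1:=\inf_{\rho\geq0}\frac{\log(1+\delta e^{c\rho})}{1+\rho}>0.
\]
Then
\[
e^{c_1N}\leq\prod_{j\in J}\big(1+\delta e^{c\rho(\beta_j)}\big)=\sum_{J'\subset J}\delta^{|J'|}\prod_{j\in J'}e^{c\rho(\beta_j)}.
\]
The sum in the proposition is thus at most $\sum_k\delta^k\Sigma_k\leq2C_0$.
\end{proof}

The second estimate compares arbitrary paths with bridges. Fix an integer $m\geq4$. For a path $\gamma$ from $0$, let $J:=\max\{0,\lfloor\ell\cdot X(\gamma)/m\rfloor\}$. For $0\leq j<J$, let $\alpha_j$ be the part of $\gamma$ from time $S_{jm}$ until the first subsequent time at which the level is at least $(j+1)m$. These parts follow one another in time. Each $\alpha_j$ is a crossing of order at most $(m+2)/h_0$, and its departure sites have levels in $[jm,(j+1)m)$. Put
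\[
U_m(\gamma):=\sum_{j<J}|\alpha_j|.
\]
The rest of $\gamma$ consists of $J+1$ \emph{connectors}, numbered $0,\dots,J$ in order. Connector $i$ starts below level $im+1$. Its net gain in level is at most $1$ if $i<J$, and at most $m$ if $i=J$.

\begin{prop}\label{skeleton}
Suppose that $\lambda\geq0$ and $\psi(\theta,\lambda)\leq1$. Let $t\geq0$ and $b:=\|\theta-t\ell\|$. There are constants $C$, independent of $m$, and $C_m$ such that for all $n$,
\[
\sum_{|\gamma|=n}W(\gamma)\exp\big\{\theta\cdot X(\gamma)-\lambda U_m(\gamma)-b\,(n-U_m(\gamma))\big\}\leq C_m\,e^{Cn(\log m)/m}.
\]
In particular, if $b\leq\lambda$, then $\Ls(\theta)\leq\lambda$.
\end{prop}
\begin{proof}
Fix $J\leq n/m$, the lengths $k_i$ and displacements $y_i$ of the connectors, and the crossings up to translation. We have $\theta\cdot y_i-bk_i\leq t\ell\cdot y_i$. By \eqref{sub}, the sum over connector $i$ with $\w$ fixed therefore contributes at most $e^t$, or $e^{tm}$ if $i=J$. The expectation then factorizes over the crossings. By Lemma \ref{basic}(c), the sum over each crossing contributes at most $Cm$. Finally, since $\sum_ik_i\leq n$, the number of choices for the $k_i$ and $y_i$ is at most
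\[
e^{n/m}\Big(\sum_{k\geq0}(2k+1)^de^{-k/m}\Big)^{J+1}\leq e^{n/m}(Cm^{d+1})^{J+1}.
\]
The total is at most $e^{tm+n/m}\sum_{J\leq n/m}(Cm^{d+2})^{J+1}$, which gives the stated bound. If $b\leq\lambda$, it follows that $\Ls(\theta)\leq\lambda+C(\log m)/m$, and we let $m\to\infty$.
\end{proof}

\section{Analyticity Outside the Linear Pieces}\label{analytic}

\begin{prop}\label{gap}
Suppose that $\|\theta-t\ell\|<\Ls(\theta)$ for some $t>0$. Then $\psi$ is finite in a neighborhood of $(\theta,\Ls(\theta))$, and $\psi(\theta,\Ls(\theta))=1$.
\end{prop}
\begin{proof}
Let $\lambda:=\Ls(\theta)$ and $b:=\|\theta-t\ell\|<\lambda$. By \eqref{sub}, the paths $\beta$ of length $k$ from a given site with $|\ell\cdot X(\beta)|\leq1$ have total quenched weight at most $e^{t-(\lambda-b)k}$. Since $\rho(\beta)\leq|\beta|$, condition \eqref{hyp} holds for the class of \emph{all} paths, with any $c<(\lambda-b)/2$. For this class $N=\lfloor\ell\cdot X(\gamma)\rfloor$, so Lemma \ref{basic}(a) and Proposition \ref{surgery} give
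\[
\psi(\theta+c_1\ell,\lambda)<\infty.
\]

On the other hand, $\Ls(\theta-t\ell)\leq b<\lambda$ by \eqref{bounds}. By Lemma \ref{basic}(a), $(\theta-t\ell,\lambda)$ is thus an interior point of the convex set $\{\psi<\infty\}$. The point $(\theta,\lambda)$ lies strictly between this point and $(\theta+c_1\ell,\lambda)$. It is therefore an interior point as well.

If $\psi(\theta,\lambda)<1$, then by continuity $\psi(\theta,\lambda')<1$ for some $\lambda'\in(b,\lambda)$. Proposition \ref{skeleton} then gives $\Ls(\theta)\leq\lambda'$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{dual}}]
Let $\theta_0\notin K$ and take $\ell:=\theta_0/\|\theta_0\|$. Since $\Ls$ is continuous, Proposition \ref{gap} applies with this $\ell$ and $t=\|\theta_0\|$ to all $\theta$ near $\theta_0$. Thus $\psi(\theta,\Ls(\theta))=1$ near $\theta_0$. The function $\psi$ is analytic near $(\theta_0,\Ls(\theta_0))$, and $\partial_\lambda\psi<0$. By the implicit function theorem, $\Ls$ is analytic near $\theta_0$.

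As in \cite{Y}, we differentiate the identity twice. With $w$ evaluated at $(\theta,\Ls(\theta))$ and sums taken over $\cI$, this gives
\begin{equation}\label{derivatives}
\nabla\Ls=\frac{\sum w(\gamma)X(\gamma)}{\sum w(\gamma)|\gamma|},\qquad
\xi\cdot D^2\Ls\,\xi=\frac{\sum w(\gamma)\big(\xi\cdot X(\gamma)-|\gamma|\,\xi\cdot\nabla\Ls\big)^2}{\sum w(\gamma)|\gamma|}.
\end{equation}
The last expression is positive for $\xi\neq0$, by Lemma \ref{basic}(b).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}(a)}]
By \eqref{bounds}, $H_*$ is finite on $D$, and all subgradients of $\Ls$ lie in $\overline D$. By Theorem \ref{dual}, $\nabla\Ls$ is an open map on $\R^d\setminus K$, so its values there lie in $D$.

Subgradients at points $\theta\in K$ also lie in $D$. Indeed, suppose that $v\in\partial\Ls(\theta)$ and $\|v\|_1=1$. Choose $\xi$ with $\|\xi\|=\xi\cdot v=1$. For large $r$ we have $\theta+r\xi\notin K$, and convexity gives $\xi\cdot\nabla\Ls(\theta+r\xi)\geq1$. This is impossible for a gradient in $D$.

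For $v\in D$, the function $H_*$ is affine on $[0,v]$ if and only if it has a common subgradient at $0$ and $v$. Since $\partial H_*(0)=K$, duality gives
\begin{equation}\label{Lformula}
\cL=\bigcup_{\theta\in K}\partial\Ls(\theta).
\end{equation}
Hence $\cL$ is a compact subset of $D$.

Let $v\in D\setminus\cL$ and $\theta\in\partial H_*(v)$. Then $\theta\notin K$, so $v=\nabla\Ls(\theta)$. By Theorem \ref{dual}, $\nabla\Ls$ has an analytic local inverse $\theta(\cdot)$ near $v$. There we have $H_*(v')=\theta(v')\cdot v'-\Ls(\theta(v'))$, which is analytic and has Hessian $(D^2\Ls(\theta(v')))^{-1}$.
\end{proof}

\section{Differentiability of the Annealed Rate Function}\label{diff}

To treat the points of $\cL$, we need the renewal equation on the boundary of $K$, where Proposition \ref{gap} does not apply. We show that it holds whenever $\Ls$ leaves $K$ with a positive slope along a ray from the origin.

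\begin{prop}\label{critical}
Let $g(t):=\Ls(t\ell)$. Suppose that $t_0\geq0$, that $g(t_0)=0$, and that the right derivative $s:=g'(t_0+)$ is positive. Then
\[
\psi(t_0\ell,0)=1\quad\text{and}\quad\sum_{\gamma\in\cI}W(\gamma)e^{t_0\ell\cdot X(\gamma)}|\gamma|<\infty.
\]
\end{prop}
\begin{proof}
For $t>t_0$, let $w_t$ be the weight $w$ at $(t\ell,g(t))$. By Proposition \ref{gap}, $w_t$ is a probability measure on $\cI$ with finite mean length $\mu_t$. It is enough to show that $\mu_t\leq C$ for all $t$ in some interval $(t_0,t_1)$. Indeed, Markov's inequality then gives $\sum_{|\gamma|\leq n}w_t(\gamma)\geq1-C/n$. Letting $t\downarrow t_0$ and then $n\to\infty$, we obtain $\psi(t_0\ell,0)\geq1$. Lemma \ref{basic}(a) and Fatou's Lemma give the rest.

Put $\eta:=s/16$. Choose $t_1>t_0$ so close to $t_0$ that
\[
2\e:=(t_1-t_0)s-(1-\eta)g(t_1)>0.
\]
By Proposition \ref{skeleton} with $\theta=t_1\ell$, $\lambda=g(t_1)$ and $b=0$, we can fix $m$ such that
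\begin{equation}\label{t1}
\sum_{|\gamma|=n}W(\gamma)e^{t_1\ell\cdot X(\gamma)-g(t_1)U_m(\gamma)}\leq C_me^{\e n}\qquad\text{for all }n.
\end{equation}

Now fix $t\in(t_0,t_1)$. Let $\gamma$ be the concatenation of $k$ independent bridges $\gamma^1,\dots,\gamma^k$ with law $w_t$, and write $n:=|\gamma|$. Each possible value of $\gamma$ has probability $w_t(\gamma)$. As $k\to\infty$, the law of large numbers and \eqref{derivatives} give $n/k\to\mu_t$ and $\ell\cdot X(\gamma)/n\to g'(t)$. Also, $g'(t)>s$ because $g$ is strictly convex on $(t_0,\infty)$.

Suppose that $\ell\cdot X(\gamma)\geq sn$ and $U_m(\gamma)\leq(1-\eta)n$. Since $g(t)\geq(t-t_0)s$, we then have
\[
t\ell\cdot X(\gamma)-g(t)n\leq t_1\ell\cdot X(\gamma)-g(t_1)U_m(\gamma)-2\e n.
\]
By \eqref{t1}, this case has probability at most $\sum_{n\geq k}C_me^{-\e n}$. So, with probability tending to $1$,
\begin{equation}\label{typical}
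J\geq sn/m-1,\quad\text{and the connectors have total length at most }\eta n.
\end{equation}

Let $r:=\lceil4m/s\rceil$. Call $j\in\{0,\dots,J-1\}$ \emph{regular} if the path stays below level $jm+m/2$ up to time $S_{jm}$, and $S_{(j+1)m}-S_{jm}\leq r$. The second condition fails for at most $n/r$ values of $j$. If the first fails, then level $jm+m/2$ is reached by some connector $i\leq j$. The length of that connector exceeds $(j-i)m+m/2-1\geq(j-i+1)m/4$. A connector of length $l$ thus accounts for at most $4l/m$ values of $j$. On the event \eqref{typical}, the number of regular $j$ is therefore at least
\begin{equation}\label{regular}
\frac{sn}m-1-\frac{4\eta n}m-\frac nr\geq\frac{sn}{2m}-1.
\end{equation}

Let $N$ be as in Proposition \ref{surgery} for the class of paths of length at most $r$. This class satisfies \eqref{hyp} with $c=1$ and $A=(r+1)e^{t_1+2r}$. Hence $\sum_{\gamma'\in\cI}w_t(\gamma')N(\gamma')\leq C$, uniformly in $t\in(t_0,t_1)$.

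If $j$ is regular, then $|\beta_h|\leq r$ for every $h$ in the interval $I_j:=[jm+m/2,(j+1)m]$. Either some factor $\gamma^i$ ends at a level in $I_j$, or a single factor $\gamma^i$ spans $I_j$. In the second case, $I_j$ contains a level which lies a positive integer above the initial level of $\gamma^i$. At this level $\gamma$ and $\gamma^i$ have the same return path, so the level is counted by $N(\gamma^i)$. The intervals $I_j$ are disjoint, and so there are at most $\sum_{i\leq k}(1+N(\gamma^i))$ regular $j$. We compare this with \eqref{regular}, divide by $k$, and let $k\to\infty$. The result is $s\mu_t/(2m)\leq1+C$, as required.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}(b)}]
A convex function which is differentiable on an open set is $C^1$ there. So it suffices to rule out two distinct subgradients $\theta_1,\theta_2$ of $H_*$ at a point $v\in D\setminus\{0\}$. If these exist, then $\Ls$ is affine on $[\theta_1,\theta_2]$, and $v$ is a subgradient of $\Ls$ at each point of this segment. By Theorem \ref{dual}, the segment lies in $K$. Consequently $\theta\cdot v=H_*(v)\geq0$ on the segment.

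\medskip\noindent\textbf{Case I: $H_*(v)>0$.}
Let $\theta:=(\theta_1+\theta_2)/2$, which is non-zero. Take $t_0:=\|\theta\|$ and $\ell:=\theta/t_0$. Then $g'(t_0+)\geq\ell\cdot v>0$, so $\psi(\theta,0)=1$ by Proposition \ref{critical}. However, Lemma \ref{basic}(b) and the strict convexity of the exponential give
\[
\psi(\theta,0)<\tfrac12\psi(\theta_1,0)+\tfrac12\psi(\theta_2,0)\leq1,
\]
a contradiction.

\medskip\noindent\textbf{Case II: $H_*(v)=0$.}
We may assume that $\theta_1\neq0$, and we have $\theta_1\cdot v=0$. Since $0\neq v\in\partial\Ls(0)$, the origin is not an interior point of $K$. By Lemma \ref{range}, $P$ is flat. Thus $a$ is itself a uniformly elliptic, i.i.d.\ environment, and its annealed rate function is $H_*$. By Theorem \ref{varadhan}, the zero set of $H_*$ lies in the line through $0$ and $v$.

Apply Proposition \ref{critical} with $\ell:=v/\|v\|$ and $t_0:=0$. It shows that $W$ is a probability measure on $\cI$ with finite mean length $\mu$. Let $u:=\mu^{-1}\sum_{\gamma\in\cI}W(\gamma)X(\gamma)$. For every $\theta$, Lemma \ref{basic}(a) and Jensen's inequality give
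\[
1\geq\psi(\theta,\Ls(\theta))\geq e^{\mu(\theta\cdot u-\Ls(\theta))}.
\]
Hence $H_*(u)=0$. It follows that $u$ is a multiple of $v$, and so $\theta_1\cdot u=0$. For $\theta=\theta_1$, Jensen's inequality is then an equality. This means that $\theta_1\cdot X(\gamma)=0$ for all $\gamma\in\cI$, contrary to Lemma \ref{basic}(b).
\end{proof}

\section{The Linear Pieces for Non-flat Laws}\label{linear}

In this section $d\geq2$ and $P$ is not flat. We will prove a mass gap on the boundary of $K$. Condition \eqref{hyp} will be checked for paths starting at sites around which there is enough killing.

\subsection{Estimates for the Killed Walk}

Call $x$ a \emph{killing site} if $\sum_ea(x,e)\leq1-\e_0$. Here $\e_0>0$ is fixed so that this event has probability $p_0>0$. Let $G(x,r)$ be the largest distance from a site within distance $r$ of $x$ to the set of killing sites. From any such site, the walk dies within $G(x,r)+1$ steps with probability at least $\e_0\kappa^{G(x,r)}$. By the Markov property, for every $p\geq1$,
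\begin{equation}\label{life}
\tilde E^x_\w[\zeta^p;\,\Delta\leq r]\leq C_p\,e^{C_pG(x,r)}.
\end{equation}

\begin{lem}\label{moments}
There is an $\e>0$ such that $\tilde\E[\zeta^pe^{\e\Delta}]<\infty$ for all $p\geq1$. Consequently, $\sum_\gamma W(\gamma)|\gamma|^pe^{\e\rho(\gamma)}<\infty$ for all $p\geq1$, where the sum is over all paths from $0$.
\end{lem}
\begin{proof}
We have $P(G(0,0)>k)\leq e^{-ck^d}$. Since $d\geq2$, all exponential moments of $G(0,0)$ are finite. By \eqref{life} and a union bound, $\tilde\E[\zeta^{2p};\Delta\leq r]\leq C(1+r)^d$. Lemma \ref{range} and the Cauchy--Schwarz inequality then give $\tilde\E[\zeta^p;\Delta=r]\leq C(1+r)^{d/2}q^{r/2}$. Any $\e<\frac12\log(1/q)$ will do. The sum over paths is at most $\tilde\E[\zeta^{p+1}e^{\e\Delta}]$.
\end{proof}

Partition $\Z^d$ into cubes of side $L$. A cube is \emph{empty} if it contains no killing site. An \emph{animal} is a finite set of cubes which is connected through common faces. An animal of $k$ cubes has diameter at most $dLk$. Call a site \emph{good} if, in every animal containing its cube, at most half of the cubes are empty. Otherwise, call it \emph{bad}.

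\begin{lem}\label{good}
For each $L$ there are $c,A>0$ such that, for every $\w$ and every good site $x$,
\[
\sum_{\beta:\,\beta_0=x}a_\w(\beta)e^{2c\rho(\beta)}\leq A.
\]
\end{lem}
\begin{proof}
Constants in this proof depend on $L$. On entering a non-empty cube, the walk has probability at least $\e_0\kappa^{dL}$ of dying before it leaves. So it visits more than $k$ non-empty cubes with probability at most $(1-\e_0\kappa^{dL})^k$. The visited cubes form an animal. If $\Delta\geq r$, then there are at least $r/(dL)$ of them, and at least half are non-empty. Hence $\tilde P^x_\w(\Delta\geq r)\leq Ce^{-c'r}$.

Next, let $y$ be within distance $r$ of $x$ and at distance $z\geq2dL$ from the killing sites. The cube of $y$ is the center of a block of at least $(z/2dL)^d$ empty cubes. We can join this block to the cube of $x$ by at most $r+1$ further cubes. Since $x$ is good, $(z/2dL)^d\leq r+1$. Thus $G(x,r)\leq C(1+r)^{1/d}$.

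By \eqref{life} and the Cauchy--Schwarz inequality, the sum in the lemma is at most
\[
\tilde E^x_\w[\zeta e^{2c\Delta}]\leq C\sum_{r\geq0}\exp\big\{2cr-c'r/2+C(1+r)^{1/d}\big\}.
\]
This is finite for $c<c'/4$, because $d\geq2$.
\end{proof}

For $M\geq1$ and an integer $h\geq1$, let $B_h$ be the following event: there is a connected set $\Gamma\ni0$ of at most $Mh$ sites which has bad sites in at least $h/2$ of the layers $\{x:j\leq\ell\cdot x<j+1\}$, $j\in\Z$.

\begin{lem}\label{bad}
Given $M\geq1$ and $M'>0$, if $L$ is large enough, then $P(B_h)\leq2e^{-M'h}$ for all $h\geq1$.
\end{lem}
\begin{proof}
On $B_h$, choose for each bad site of $\Gamma$ an animal which contains its cube and is more than half empty. Go through these animals in order of decreasing size, and keep those which are disjoint from all animals already kept. Denote the kept animals by $F_i$ and their sites by $x_i$.

Every bad site of $\Gamma$ is within distance $2dL|F_i|$ of some $x_i$. The sites within this distance of $x_i$ meet at most $6dL|F_i|$ layers. Therefore $n:=\sum_i|F_i|\geq h/(12dL)$.

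The $F_i$, together with the cubes meeting $\Gamma$, form an animal containing the cube of $0$. It has at most $Mh+n$ cubes, and at least $n/2$ of them are empty. The number of choices for such an animal and a subset of it is at most $C^{Mh+n}$, where $C$ depends only on $d$. Hence, for large $L$,
\[
P(B_h)\leq\sum_{n\geq h/(12dL)}C^{Mh+n}(1-p_0)^{L^dn/2}\leq2C^{Mh}e^{-cL^{d-1}h},
\]
with $c>0$ independent of $L$. Since $d\geq2$, the lemma follows.
\end{proof}

\subsection{The Mass Gap on the Boundary of $K$}

Recall from Lemma \ref{range} that $0$ is an interior point of $K$.

\begin{prop}\label{boundary}
Let $\theta\in\partial K$, $t:=\|\theta\|$ and $\ell:=\theta/t$. There is an $\e'>0$ such that
\[
\sum_{\gamma\in\cI}W(\gamma)\,|\gamma|^2\,e^{\theta\cdot X(\gamma)+\e'\|X(\gamma)\|_1}<\infty.
\]
\end{prop}
\begin{proof}
Choose $M$ with $q^{M/2}\leq e^{-(t+2)}$. Then choose $L$ as in Lemma \ref{bad} with $M':=2(t+2)$. Let $\cG_\w$ be the class of paths starting at a good site. By Lemma \ref{good}, it satisfies \eqref{hyp} at $(\theta,0)$, so Proposition \ref{surgery} applies.

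Let $\cI_h$ be the set of $\gamma\in\cI$ with $\lfloor\ell\cdot X(\gamma)\rfloor=h$. Proposition \ref{surgery} gives
\[
\sum_{\gamma\in\cI_h}E_P\big[a_\w(\gamma);\,N\geq h/2\big]\leq C_1e^{-(t+c_1/2)h}.
\]
If $\gamma\in\cI_h$ and $N<h/2$, then $\gamma_{T_j}$ is bad for more than $h/2$ of the levels $j=1,\dots,h$. These sites lie in different layers. So either $\gamma$ visits more than $Mh$ sites, or $B_h$ occurs. By Lemmas \ref{range}, \ref{moments} and \ref{bad} and the Cauchy--Schwarz inequality,
\[
\sum_{\gamma\in\cI_h}E_P\big[a_\w(\gamma);\,N<h/2\big]\leq\tilde\E[\zeta;\,R>Mh]+\tilde\E[\zeta;\,B_h]\leq Ce^{-(t+2)h}.
\]
Summing over $h$, we find that $\psi(t'\ell,0)<\infty$ for some $t'>t$.

Let $\delta:=1-t/t'$, and let $\e$ be as in Lemma \ref{moments}. By H\"older's inequality, the sum in the proposition with $\e':=\delta\e$ is at most
\[
\psi(t'\ell,0)^{1-\delta}\Big(\sum_{\gamma\in\cI}W(\gamma)|\gamma|^{2/\delta}e^{\e\rho(\gamma)}\Big)^{\delta}<\infty.\qedhere
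\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{nonflat}}]
Fix $\theta_0\in\partial K$ and let $\ell:=\theta_0/\|\theta_0\|$. Choose a small neighborhood of $\theta_0$ of the form
\[
V:=\{r\theta:\theta\in O,\ |r-1|<\e\},
\]
where $O$ is a connected, relatively open neighborhood of $\theta_0$ in $\partial K$. Then $V\setminus K$ is connected. By Proposition \ref{boundary}, if $V$ is small enough, then $\psi$ is analytic on $V\times(0,\infty)$, and both $\psi(\cdot,0)$ and $\partial_\lambda\psi(\cdot,0+)$ are analytic on $V$. Moreover, the series for $\psi$ and for its derivatives up to order two converge uniformly on $V\times[0,\infty)$.

By Theorem \ref{dual}, the function $\theta\mapsto\psi(\theta,\Ls(\theta))$ is analytic on $V\setminus K$. By Proposition \ref{gap}, it equals $1$ in a neighborhood of $r\theta_0$ for $1<r<1+\e$. It therefore equals $1$ on all of $V\setminus K$, and \eqref{derivatives} holds there. By continuity, $\psi(\cdot,0)=1$ on $V\cap\partial K$. We also have $\psi(\cdot,0)>1$ on $V\setminus K$ and $\psi(\cdot,0)\leq1$ on $K$. Since $\ell\cdot\nabla_\theta\psi>0$, it follows that
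\[
V\cap\partial K=\{\theta\in V:\psi(\theta,0)=1\},
\]
and that this set is an analytic hypersurface. The Hessian of $\psi(\cdot,0)$ is positive definite by Lemma \ref{basic}(b), so the hypersurface has positive Gaussian curvature. As $\partial H(0)=\theta_*+K$, this proves (a). In particular, the Gauss map $\nu:\partial K\to S^{d-1}$ is an analytic diffeomorphism.

For $\theta\in V\cap\partial K$, let
\[
u(\theta):=\frac{\sum_{\gamma\in\cI}W(\gamma)e^{\theta\cdot X(\gamma)}X(\gamma)}{\sum_{\gamma\in\cI}W(\gamma)e^{\theta\cdot X(\gamma)}|\gamma|}.
\]
This is an analytic function of $\theta$ and a positive multiple of $\nu(\theta)$. Every subgradient of $\Ls$ at $\theta$ is an outward normal to $K$, and hence a non-negative multiple of $u(\theta)$. By \eqref{derivatives}, $\nabla\Ls(r\theta)\to u(\theta)$ as $r\downarrow1$. Thus the largest value of $\theta\cdot v$ over $v\in\partial\Ls(\theta)$ is $\theta\cdot u(\theta)>0$. We conclude that
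\[
\partial\Ls(\theta)=[0,u(\theta)].
\]
In particular, $u(\theta)$ does not depend on the choice of $\theta_0$. Since $\partial\Ls=\{0\}$ in the interior of $K$, formula \eqref{Lformula} gives (b), with $r_0(\xi)$ the Euclidean length of $u(\nu^{-1}(\xi))$.

On $\cL\setminus\{0\}$ we have $H_*(v)=v\cdot\nu^{-1}(v/\|v\|_2)$. So $H$ is analytic in the interior of $\cL\setminus\{0\}$. It is analytic on $D\setminus\cL$ by Theorem \ref{main}, and it is not differentiable at $0$ by (a).

Finally, consider a point $u(\theta)$ of $\partial\cL$. As $r\downarrow1$, the matrix $D^2\Ls(r\theta)$ in \eqref{derivatives} converges to a finite limit, which is positive definite by Lemma \ref{basic}(b). Hence $D^2H$ has a positive definite limit along the points $\nabla\Ls(r\theta)$, which tend to $u(\theta)$. On the other hand, the second derivative of $H$ in the direction $u(\theta)$ vanishes along the segment $(0,u(\theta))$. Therefore $H$ is not $C^2$ in any neighborhood of $u(\theta)$, and (c) is proved.
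\end{proof}

\end{document}
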